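\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\M{\mathcal M}
\def\Reg{\mathcal R}
\def\O{\mathcal O}
\def\Co{\mathcal C}
\def\Y{\mathcal Y}
\def\ii{\sqrt{-1}}
\DeclareMathOperator\Vol{Vol}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\mld{mld}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\rmax{\widetilde{max}}

\begin{document}

\title{K\"ahler--Hadamard manifolds, Euclidean volume growth, and uniformization}
\author{Claude}
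\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete simply connected K\"ahler manifold with nonpositive sectional curvature and Euclidean volume growth is biholomorphic to $\C^n$, in every dimension $n$. The biholomorphism identifies the holomorphic functions of polynomial growth with the polynomials.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g,J,\omega)$ be a \emph{K\"ahler--Hadamard manifold} of complex dimension $n$, that is, a complete simply connected K\"ahler manifold with nonpositive sectional curvature. It is known that $M$ is Stein \cite{Wu} and symplectomorphic to $\R^{2n}$ \cite{McD}. The complex structure is far from being determined, since $\C^n$ and all bounded symmetric domains occur. The problem of recognizing $\C^n$ among these manifolds by a geometric condition goes back to Greene and Wu. We show here that the volume of large balls suffices.

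Recall that $\Vol B(x,r)\geq v_nr^{2n}$, where $v_n$ is the volume of the unit ball of $\C^n$, and that the ratio of the two sides increases with $r$. Its limit as $r\to\infty$ does not depend on $x$, and is called the \emph{asymptotic volume ratio}. When it is finite we say that $M$ has \emph{Euclidean volume growth}.

\begin{thm}\label{main}
Let $M$ be a K\"ahler--Hadamard manifold of complex dimension $n$ with Euclidean volume growth. Then
\begin{itemize}
\item[(I)] there is a biholomorphism $u=(u_1,\dots,u_n):M\to\C^n$;
\item[(II)] it can be chosen so that the ring of holomorphic functions of polynomial growth on $M$ is $\C[u_1,\dots,u_n]$.
\end{itemize}
\end{thm}

We deduce this from a uniform local statement. Denote by $P$ the unit polydisc in $\C^n$.

\begin{thm}\label{charts}
Given $n$ and $V$ there is $\kappa_0>0$ with the following property. If $M$ is a K\"ahler--Hadamard manifold of complex dimension $n$ with asymptotic volume ratio at most $V$, then for all $x\in M$ and $s>0$ there is a holomorphic embedding $\Psi:P\to M$ with $\Psi(0)=x$ and
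$$B(x,\kappa_0s)\subset\Psi(P)\subset B(x,s).$$
Consequently every pointed Gromov--Hausdorff limit of such manifolds is a complex manifold.
\end{thm}

Siu and Yau \cite{SY} proved that $M\simeq\C^n$ when the sectional curvature is bounded below by $-A(1+r)^{-2-\epsilon}$, and Greene and Wu \cite{GW1} relaxed this to an integral condition. These hypotheses imply Euclidean volume growth. It was found afterwards that for $n\geq2$ the hypothesis of Siu and Yau forces the metric to be flat \cite{MSY,GW2}. Theorem \ref{main} assumes no lower bound on the curvature, and it applies to non-flat metrics. The simplest examples are products of nonpositively curved planes of finite total curvature. For these the curvature need not decay, and the asymptotic cone can have non-isolated metric singularities. Topological consequences of volume growth in nonpositive curvature are studied in \cite{Na}.

Neither hypothesis of Theorem \ref{main} can be relaxed in the obvious way. A rotationally symmetric plane $dr^2+f(r)^2d\theta^2$ with $f$ convex and $f\sim r^{1+\epsilon}$ is conformal to the disc, and its product with $\C^{n-1}$ has volume growth $r^{2n+\epsilon}$. For $n\geq 2$ the quadric $\{\sum z_i^2=1\}\subset\C^{n+1}$ is simply connected, with nonpositive \emph{bisectional} curvature and Euclidean volume growth, but it is not contractible.

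The counterpart of Theorem \ref{main} (I) for nonnegative bisectional curvature is the maximal volume growth case of Yau's uniformization conjecture. It is due to Chau and Tam \cite{CT} for bounded curvature, and to Liu \cite{Liu} and Lee and Tam \cite{LT} in general. Liu's proof, like the theory of K\"ahler limit spaces in \cite{DS,DL}, uses a lower Ricci bound to construct holomorphic functions with uniform estimates. We do not have such a bound. Instead we show that if Theorem \ref{charts} fails, then it fails for limit spaces of the form $\C^k\times N'$, where $N'$ is a complex manifold close to a cone with an isolated complex singularity. Convexity shows that certain Stein domains in $(\C^*)^k\times N'$ embed in subcritical ones. Hence the link of the cone has a contractible filling with vanishing symplectic homology, and this forces the cone to be smooth.

The use of symplectic homology to control a singularity is due to McLean \cite{McL}, and to Li and Zhou \cite{LZ1}, who applied it to compactifications of $\C^n$. A formula in \cite{LZ1} shows that the minimal log discrepancy of our cone equals its dimension. Smoothness is then predicted by a conjecture of Shokurov, for which see \cite{LZ2,La}. We prove the special case that we need, starting from the orbifold curves of \cite{LZ2}.

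Section \ref{s2} collects the tools. Section \ref{s3} studies the complex geometry of limit spaces, and Section \ref{s4} contains the smoothness criterion for cones. The two theorems are proved in Section \ref{s5}.

\medskip
\noindent\textbf{Notation.} We write psh for plurisubharmonic, $\rmax$ for a regularized maximum, $d_p$ for the distance from $p$, and $g_0$ for the Euclidean metric. We pass to subsequences without changing indices.

\section{Preliminaries}\label{s2}

\subsection{Comparison geometry}

Fix $n$ and $V$, and let $\M$ be the class of manifolds in Theorem \ref{charts}. It is invariant under scaling. Let $M\in\M$, $x\in M$ and $r=d_x$, and let $\theta\geq1$ be the Jacobian of $\exp_x$, viewed as a function on $M$. Then $\exp_x^{-1}$ is $1$-Lipschitz, and
\begin{equation}\label{hess}
\nabla^2(r^2/2)=g+E,\qquad E\geq0,\qquad r\partial_r\log\theta=\tr E.
\end{equation}

Balls in $M$ are contractible and have volume comparable to $r^{2n}$. By a theorem of Semmes \cite[Theorem B.10]{Se}, $M$ therefore satisfies a $(1,1)$-Poincar\'e inequality with constants depending only on $n$ and $V$. We use two consequences for a holomorphic function $h$ on $B(x,s)$ with $|h|\leq1$. The first is the De Giorgi--Moser estimate \cite{SC}
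\begin{equation}\label{holder}
|h(y)-h(y')|\leq C(d(y,y')/s)^{\beta},\qquad y,y'\in B(x,s/2),
\end{equation}
with $\beta>0$. The second follows from Caccioppoli's inequality, the pointwise estimate by the maximal function of $|\nabla h|$ \cite[Theorem 3.2]{HK}, and Lipschitz extension. For each $\lambda\geq1$ there is a $C\lambda s^{-1}$-Lipschitz function $h^\lambda$ on $B(x,cs)$ with
\begin{equation}\label{lusin}
|h^\lambda|\leq2,\qquad \Vol\{h^\lambda\neq h\}\leq C\lambda^{-2}s^{2n}.
\end{equation}
The constants $C,c,\beta$ depend only on $n$ and $V$. We also recall

\begin{lem}\label{logd}
The function $\log d$ is psh on $M\times M$.
\end{lem}
\begin{proof}
Let $(v,w)$ be a tangent vector at $(y,y')$, where $y\neq y'$. Let $T$ be the unit tangent at $y'$ of the geodesic from $y$, and let $a$ be $w$ minus the parallel transport of $v$. By the second variation formula the Hessian of $\log d$ on $(v,w)$ is at least $d^{-2}(|a|^2-2\langle a,T\rangle^2)$. Adding the same expression for $Ja$ gives a nonnegative number.
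\end{proof}

Convergence of spaces always means pointed measured Gromov--Hausdorff convergence. The class $\M$ is precompact, and its limits are proper geodesically complete CAT(0) spaces. We call a limit $(X,x)$ a \emph{cone} if it is a Euclidean metric cone with vertex $x$ and the measure of $B(x,R)$ is proportional to $R^{2n}$. Every blow-up of a limit space at a point is a cone, by \cite{LN} and the monotonicity of the volume ratio.

\subsection{Almost splitting}

We say that a space \emph{splits} $\R^l$ if it is isometric to a product $\R^l\times Y$. The functions in the next lemma are a form of the strainers of Lytchak and Nagano \cite{LN}.

\begin{lem}\label{split}
Suppose $(M_i,x_i)\to(Z,x)$ with $M_i\in\M$. Then $Z$ splits $\R^l$ if and only if there are $R_i\to\infty$ and smooth convex functions $b_\alpha,b_\alpha'$, $1\leq\alpha\leq l$, on $B(x_i,R_i)$ such that
\begin{equation}\label{strain}
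\sup_{B(x_i,R_i)}\big(|\nabla(b_\alpha+b'_\alpha)|+|\langle\nabla b_\alpha,\nabla b_\beta\rangle-\delta_{\alpha\beta}|\big)\to0 .
\end{equation}
Given a splitting, we can arrange that $b=(b_\alpha)$ converges to the projection $z:Z\to\R^l$ and that $e=\sum_\alpha(b_\alpha+b'_\alpha)$ converges to zero.
\end{lem}
\begin{proof}
Suppose that $b_\alpha,b'_\alpha$ are convex and that $|\nabla(b_\alpha+b'_\alpha)|=o(1)$. Along a unit speed geodesic both derivatives increase, and their sum is $o(1)$. So the derivative of $b_\alpha$ oscillates by $o(1)$, and
\begin{equation}\label{affine}
b_\alpha(\exp_yv)-b_\alpha(y)=\langle\nabla b_\alpha(y),v\rangle+o(1)|v|.
\end{equation}

Let $Z=\R^l\times Y$ and $z(x)=0$. Take points $p_\alpha^\pm\in M_i$ near the points at distance $L_i$ from $x$ on the $\alpha$-th coordinate line, where $L_i\to\infty$ slowly. The convex functions $b_\alpha=d_{p_\alpha^-}-L_i$ and $b'_\alpha=d_{p_\alpha^+}-L_i$ converge to $z_\alpha$ and $-z_\alpha$. Their sum is convex and tends to zero, so its gradient tends to zero uniformly on bounded sets. Maximizing over unit vectors $v$ in \eqref{affine} shows that $|\nabla\langle a,b\rangle|\to|a|$ uniformly on bounded sets, for each $a\in\R^l$. This gives \eqref{strain} if $R_i\to\infty$ slowly.

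Conversely assume \eqref{strain}. By \eqref{affine}, $b-b(x_i)$ subconverges to a $1$-Lipschitz map $z$ which is affine along geodesics. Through each point there is a line along which $z_1$ has slope one and the other $z_\alpha$ are constant. These lines realize the nearest point projections between the convex level sets of $z_1$, so any two of them are parallel. Hence $Z=\R\times\{z_1=0\}$ by \cite[II.2.14]{BH}, and we repeat the argument on $\{z_1=0\}$.
\end{proof}

Notice that \eqref{strain} is preserved when we move the base point within $B(x_i,R_i/2)$ and blow up by any factor. The next lemma upgrades information on the K\"ahler angles from most points to all points.

\begin{lem}\label{angle}
Assume \eqref{strain}. If $\omega(\nabla b_\alpha,\nabla b_\beta)$ converges to a constant in measure on bounded sets, then it converges uniformly on bounded sets.
\end{lem}
\begin{proof}
Let $p_i\in M_i$ be at bounded distance from $x_i$. We use \eqref{hess} with center $p_i$. For $b=b_\alpha$ or $b_\beta$ put
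$$\ell=b(p_i)+\langle\nabla b(p_i),\exp_{p_i}^{-1}(\cdot)\rangle,\qquad w=\nabla\ell .$$
Then $|w|\leq1+o(1)$, and $\ell-b\to0$ uniformly on $B(p_i,2)$ by \eqref{affine}. Let $\chi$ be a cutoff function on this ball which equals one on $B(p_i,1)$. Since $\Delta b\geq0$ and $\int\chi\Delta b\leq C$, we have
\begin{equation}\label{l2}
\int\chi|w-\nabla b|^2\leq o(1)+2\int\chi\langle\nabla b,\nabla(b-\ell)\rangle
=o(1)+2\int(\ell-b)\operatorname{div}(\chi\nabla b)\to0.
\end{equation}

Differentiating $r\partial_r\ell=\ell-b(p_i)$ gives $r\nabla_{\partial_r}w=-Ew$. Since $E\geq0$,
$$|\nabla_{\partial_r}w|^2\leq r^{-2}\tr E\cdot\langle Ew,w\rangle=-\tfrac12\,\partial_r\log\theta\cdot\partial_r|w|^2 .$$
By Cauchy--Schwarz, $w(y)$ differs from the parallel transport of $\nabla b(p_i)$ by at most
\begin{equation}\label{rot}
(\log\theta(y))^{1/2}\big(|\nabla b(p_i)|^2-|w(y)|^2\big)^{1/2}.
\end{equation}
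The mean of $\theta\circ\exp_{p_i}$ over the unit ball is at most $V$. So $\{\theta\leq2V\}\cap B(p_i,1)$ has volume at least $v_n/2$. By \eqref{l2} and the hypothesis, this set contains points $y_i$ at which $|w-\nabla b|\to0$ for both choices of $b$, and at which $\omega(\nabla b_\alpha,\nabla b_\beta)$ tends to the given constant. At these points \eqref{rot} tends to zero. As $\omega$ is parallel, $\omega(\nabla b_\alpha,\nabla b_\beta)(p_i)$ has the same limit.
\end{proof}

\subsection{Regular points}\label{s2.3}

\begin{defi}
Let $N$ be a complex manifold of dimension $n$ with a distance. We define $\kappa(x,s)$ to be the supremum of $t/s$ over all holomorphic embeddings $\Psi$ of a neighborhood of $\overline P$ into $N$ such that
$$\Psi(0)=x,\qquad B(x,t)\subset\Psi(P),\qquad\Psi(\overline P)\subset B(x,s).$$
If $M_i\to Z$, a point $y\in Z$ is \emph{regular} if $\liminf\kappa(y_i,1)>0$ for some $y_i\to y$.
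\end{defi}

Clearly $s\kappa(x,s)$ is nondecreasing in $s$. Let $M\in\M$ and let $\Psi$ be as above with $s=1$. Lemma \ref{logd} and the Schwarz lemma for psh functions show that $\Psi$ is uniformly Lipschitz on $\frac12P$. By \eqref{holder}, $\Psi^{-1}$ is H\"older continuous on $B(x,t/2)$, with a constant depending only on $n,V,t$. It follows that regularity does not depend on the choice of $y_i$, and that it is an open condition. Moreover, near a regular point the charts $\Psi_i$ and their inverses subconverge to mutually inverse homeomorphisms.

Let $U$ be an open set of regular points. After passing to a subsequence, countably many such limit charts cover $U$. The transition maps are holomorphic and converge smoothly. So $U$ is a complex manifold, and $\log d$ is psh on $U\times U$. Patching the charts in the usual way, we obtain for each compact $K\subset U$ open embeddings $\chi_i$ of a neighborhood of $K$ into $M_i$, compatible with the Gromov--Hausdorff approximations, such that $\chi_i^*J_i\to J$ in $C^\infty$. We refer to this as \emph{smooth convergence} on $U$. It concerns the complex structures only, and not the metrics.

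If $\Omega\subset U$ is open and Stein, then a holomorphic function $h$ on $\Omega$ is, on compact subsets, a smooth limit of $J_i$-holomorphic functions. Indeed, on a given sublevel set a strictly psh exhaustion of $\Omega$ is uniformly strictly psh for $\chi_i^*J_i$. Since $\bar\partial_{J_i}h\to0$, H\"ormander's estimate provides a small correction.

Let $\Reg$ be the class of limits $N=\lim M_i$ in which every point is regular, endowed with a complex structure obtained in this way. Applying the last paragraph to $\Psi^{-1}$, we see that charts on $N$ are limits of charts on $M_i$. Hence they satisfy the same estimates, and
\begin{equation}\label{lift}
\kappa(x,1)\leq\liminf\kappa(x_i,1).
\end{equation}
Conversely, a positive lower bound for the right side gives one for the left side, by taking a limit chart.

\begin{rmk}\label{diag}
Thus regular points and smooth convergence also make sense for a sequence $N_j\to Z$ with $N_j\in\Reg$. By a diagonal argument we can replace it by a sequence in $\M$ with the same limit, and with the same complex structure on a given open set of regular points. If $\kappa(x_j,1)\to0$ for the first sequence, we can arrange the same for the second.
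\end{rmk}

\begin{lem}\label{spsh}
For each compact $K\subset U$ there is a continuous function on $Z$ which is psh on $U$ and strictly psh near $K$. In particular, by Richberg's theorem, there is a smooth strictly psh function near $K$.
\end{lem}
\begin{proof}
It suffices to treat a neighborhood of one point $y$. Let $\Phi=\Psi_i^{-1}$ be a chart at $y_i$, and let $\chi$ be a fixed cutoff function of $d_{y_i}^2$ supported in its domain. By Cauchy--Schwarz and $\nabla^2d_{y_i}^2\geq2g$,
$$\ii\partial\bar\partial\big(\chi^2|\Phi|^2+Cd_{y_i}^2\big)\geq\tfrac12\chi^2\ii\partial\bar\partial|\Phi|^2$$
with $C$ independent of $i$. Now pass to the limit.
\end{proof}

\subsection{Symplectic homology and affine cones}

Here we state the results from symplectic and algebraic geometry that we use, beginning in Section \ref{s3.4}. A \emph{Stein domain} is a compact complex manifold $W$ with boundary, with a smooth strictly psh function whose maximum is a regular value attained exactly on $\partial W$. It is a Liouville domain \cite{CE}. Its symplectic homology $SH(W)$, taken with $\Q$ coefficients, depends only on the Liouville completion. It is unchanged if we change the function or slightly perturb the complex structure.
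\begin{itemize}
\item[(S1)] If the function is Morse and all its critical points have index less than $\dim_\C W$, then $SH(W)=0$ \cite{Ci}.
\item[(S2)] If $SH(W)=0$, then $SH(W')=0$ for every regular sublevel set $W'$. This holds because Viterbo's restriction map is a unital ring homomorphism \cite{Vi,Ri}.
\item[(S3)] If the completion of $W'$ is the product of $T^*T^k$ and the completion of $W$, then $SH(W')=SH(T^*T^k)\otimes SH(W)$ \cite{Oa}. The first factor is nonzero \cite{Vi}.
\item[(S4)] If $W$ is contractible of complex dimension $m$ and $SH(W)=0$, then the positive equivariant group $SH^{+,S^1}_d(W)$ is $\Q$ for $d=m+1,m+3,\dots$ and is zero otherwise. Indeed $SH^{S^1}(W)=0$, so this group is $H^{S^1}_{d+m-1}(W,\partial W)$ for the trivial action \cite{BO}.
\end{itemize}

By an \emph{affine cone} we mean a normal affine variety $\Co=\Spec R$, where $R=\bigoplus_{d\geq0}R_d$ and $R_0=\C$, such that the $\C^*$ action is effective and the complement $\Co^\circ$ of the vertex $o$ is smooth. The orbifold $\Y=[\Co^\circ/\C^*]$ carries an ample line bundle $L$ with $R_d=H^0(\Y,L^d)$. A positively curved metric on $L$ gives a smooth strictly psh function $\rho_0>0$ on $\Co^\circ$ with $\rho_0(\lambda\cdot y)=|\lambda|^2\rho_0(y)$. The contact manifold $\{\rho_0=1\}$ is the \emph{link}. We call $\Co$ a \emph{Fano cone} if $-K_\Y\sim_\Q aL$ with $a>0$. Its minimal log discrepancy at $o$ is then denoted by $\mld(\Co)$.

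\begin{thm}[\cite{LZ1}, Theorem 1.4]\label{LZa}
Let $\Co$ be a singular Fano cone of dimension $m$, and let $W$ be a Liouville filling of its link with $c_1(W)=0$ in $H^2(W;\Q)$. Then
$$2\mld(\Co)-2=\min\{d: SH_d^{+,S^1}(W)\neq0\}+m-3 .$$
\end{thm}

Let $\mathbb P(1,\ell)$ be the weighted projective line. Its point $\infty$ has stabilizer $\mu_\ell$ and ideal sheaf $\O(-1)$.

\begin{prop}[\cite{LZ2}, Section 2]\label{LZb}
Let $\Co$ be a Fano cone of dimension at least two.
\begin{enumerate}
\item For some $\ell\geq1$ there is a nonconstant representable morphism $\mathbb P(1,\ell)\to\Y$.
\item For any such morphism $\bar f$, the space of deformations of $\bar f$ with fixed value at $\infty$ has dimension at least $\chi(\bar f^*T_\Y(-1))$, and this number is at least $\mld(\Co)$.
\end{enumerate}
\end{prop}

The Euler characteristic in the second item is denoted by $d_{g^{-1}}(\bar f)$ in \cite{LZ2}.

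\section{Affine cones and Stein domains from limit spaces}\label{s3}

In Section \ref{s3.1} we show that translations and dilations of limit spaces are holomorphic. We apply this to the Euclidean factor in Section \ref{s3.2} and to cones in Section \ref{s3.3}. In Section \ref{s3.4} we prove a vanishing theorem for symplectic homology.

\subsection{Translations and dilations}\label{s3.1}

Let $M_i\to Z$ with $M_i\in\M$, smoothly on an open set $U$ of regular points. We view the metrics $g_i$ as defined on the domain of a limit chart. Since the charts are uniformly Lipschitz, $g_i\leq Cg_0$.

\begin{lem}\label{metric}
Along a subsequence, $g_i$ converges almost everywhere to a Hermitian form $g$ which is positive definite almost everywhere. Moreover:
\begin{enumerate}
\item Outside a proper analytic subset of the chart, $(\det g_i)^{-2}$ is locally bounded in $L^1$, uniformly in $i$.
\item If convex functions $f_i$ on $M_i$ converge locally uniformly to $f$, then $df_i\to df$ almost everywhere along a subsequence.
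\item At almost every point we have $|v|_g=\sup_p v(d_p)$ for all tangent vectors $v$, where $p$ runs over a countable dense subset of $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
The bisectional and Ricci curvatures of $g_i$ are nonpositive. So $g_i(v,v)$, for a constant vector $v$, and $\log\det g_i$ are psh. They are bounded above. The second does not tend to $-\infty$, because the chart contains a metric ball of fixed radius. Hence they subconverge in $L^1_{loc}$ and almost everywhere, and $\log\det g$ is psh.

The set where $(\det g)^{-3}$ is not locally integrable is a proper analytic subset, by the coherence of multiplier ideals. Away from it, (1) follows from the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}. Item (2) holds because convex functions are psh, and gradients of convergent psh functions converge in $L^1_{loc}$.

For (3), let $v$ be a unit vector on $M_i$. If $p$ is within $\epsilon$ of $\exp(-v)$, then $1\geq v(d_p)\geq1-C\epsilon$ by triangle comparison. Apply this to a convergent sequence of finite $\epsilon$-nets, use (2), and let $\epsilon\to0$.
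\end{proof}

Let $\xi$ be a smooth vector field on $U$ and let $\lambda$ be a continuous function. By (3), the orbits of $\xi$ have metric speed at most $\lambda$ if and only if $|\xi|_g\leq\lambda$ almost everywhere. In particular $\xi$ and $J\xi$ satisfy the same speed bounds.

\begin{lem}\label{holo}
Let $M_i'\to Z'$ be a second such sequence, converging smoothly on $U'$. Let $F_i$ be smooth $1$-Lipschitz open embeddings of larger and larger balls of $M_i$ into $M_i'$, converging to $F:Z\to Z'$. Suppose there are functions $\eta_i\geq0$, tending to zero in measure on bounded sets, such that $F_i$ has Jacobian $e^{-\eta_i}$ and $dF_i$ is within $\eta_i$ of a unitary map. Then $F$ is holomorphic on $U\cap F^{-1}(U')$.
\end{lem}
\begin{proof}
We work near a point $y$ of this set. Let $h_i\to h$ be a coordinate function of a chart at $F(y)$. Let $K$ be a small closed coordinate ball near $y$ which avoids the analytic set in Lemma \ref{metric} (1). By H\"older's inequality a set $T\subset K$ has Lebesgue measure at most $C\Vol_{g_i}(T)^{2/3}$. In particular $\eta_i\to0$ in Lebesgue measure on $K$.

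Fix $\lambda$ and put $f_i=h_i^\lambda\circ F_i$, with $h_i^\lambda$ as in \eqref{lusin}. The set $T_i\subset K$ where $f_i\neq h_i\circ F_i$ has volume at most $C\lambda^{-2}+o(1)$, and hence Lebesgue measure at most $C\lambda^{-4/3}+o(1)$. In the chart $f_i$ is $C\lambda$-Lipschitz, and almost everywhere outside $T_i$ we have $|\bar\partial f_i|\leq C\lambda\min(\eta_i,1)$. Therefore
$$\|\bar\partial f_i\|_{L^1(K)}+\|f_i-h\circ F\|_{L^1(K)}\leq C\lambda^{-1/3}+o(1).$$
Letting $i\to\infty$ and then $\lambda\to\infty$, we see that $h\circ F$ is holomorphic outside a proper analytic subset. It is continuous, so it is holomorphic.
\end{proof}

\begin{cor}\label{flows}
Translations of a Euclidean factor of $Z$ are holomorphic on $U$ if they preserve $U$. If $Z$ is a cone, the same holds for its dilations.
\end{cor}
\begin{proof}
Consider an equation $Y'=-A(\tau)Y$, where $A\geq0$ is symmetric, and put $\eta=\int\tr A\,d\tau$. The solution operator has norm at most one, has determinant $e^{-\eta}$, and is within $\eta$ of the identity. We use this in a parallel unitary frame along a curve.

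The time $t$ flow $F_i^t$ of $-\nabla b_\alpha$, $t>0$, converges to a translation. Its differential solves such an equation with $A=\nabla^2b_\alpha$. For a ball $B$ of fixed radius,
$$\int_B(1-e^{-\eta})=\int_0^t\int_{F_i^\tau(B)}\Delta b_\alpha\,d\tau\to0 .$$
Here we used $0\leq\Delta b_\alpha\leq\Delta e$, and the fact that $\Delta e\to0$ in $L^1$ on bounded sets because $|\nabla e|\to0$. So Lemma \ref{holo} applies.

For $0<t\leq1$ consider $\delta_t=\exp_x\circ\,t\circ\exp_x^{-1}$ as a map from $(M,g)$ to $(M,t^{-2}g)$. It comes from the flow of $-\nabla(r^2/2)$, and by \eqref{hess} its differential solves such an equation with $A=E$. Now
\begin{equation}\label{pinch}
\int_{B(x,R)}(1-e^{-\eta})=\Vol B(x,R)-t^{-2n}\Vol B(x,tR).
\end{equation}
This tends to zero along a sequence converging to a cone.
\end{proof}

We will use without further comment that a continuous action of a Lie group by biholomorphisms is smooth, and that a compact group of biholomorphisms of a manifold with finitely many components is a Lie group \cite[Chapter V]{MZ}.

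\subsection{The Euclidean factor}\label{s3.2}

Let $N=\lim M_i\in\Reg$. By \cite[II.6.15]{BH} we can write $N=\mathbb E\times N'$, where $\mathbb E$ is a Euclidean space whose translations are exactly the isometries of $N$ with constant displacement. Let $z:N\to\mathbb E$ be the projection and let $b:M_i\to\mathbb E$ be as in Lemma \ref{split}.

\begin{prop}\label{euclid}
There is an orthogonal complex structure $I$ on $\mathbb E$, so that $\mathbb E=\C^k$, such that $N'=\{z=0\}$ is a complex submanifold and the splitting $N=\C^k\times N'$ is holomorphic. Along a subsequence, $db\circ J-I\circ db\to0$ uniformly on bounded subsets of $M_i$.
\end{prop}
\begin{proof}
By Corollary \ref{flows}, translation in the direction of a unit vector $v\in\mathbb E$ is generated by a real holomorphic vector field $\xi_v$. Put $z_v=\langle z,v\rangle$. By Lemma \ref{metric} we have $|\xi_v|_g\leq1$ and $|dz_v|_g=1$ almost everywhere. Since $\xi_v(z_v)=1$,
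\begin{equation}\label{grad}
dz_v=g(\xi_v,\cdot)\quad\text{almost everywhere.}
\end{equation}

The orbits of $J\xi_v$ have speed at most one, so this field is complete. Thus $\xi_v$ generates a holomorphic action $\phi_\zeta$ of $\C$. For $y\neq y'$ the function
$$\zeta\mapsto\log d(\phi_\zeta y,\phi_\zeta y')$$
is subharmonic and depends only on $t=\operatorname{Im}\zeta$. So it is convex in $t$. It is at most $\log(2|t|+C)$, and hence it is constant. Thus $\phi_{\ii t}$ is an isometry. Its displacement function is convex and bounded on a geodesically complete space, so it is constant, and $\phi_{\ii t}$ is a translation of $\mathbb E$.

We conclude that $J\xi_v=\xi_{Iv}$ for a complex structure $I$ on $\mathbb E$. As $g$ is Hermitian, \eqref{grad} shows that $I$ is orthogonal and that $dz\circ J=I\circ dz$ almost everywhere. Since $z$ is Lipschitz in charts, it is holomorphic. The holomorphic action of $\mathbb E$ gives the product decomposition.

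Finally, by Lemma \ref{metric} and \eqref{grad}, $\langle J\nabla\langle b,v\rangle,\nabla\langle b,Iv\rangle\rangle\to1$ almost everywhere in charts, and hence in measure. By Lemma \ref{angle} the convergence is uniform on bounded sets. Together with \eqref{strain} this proves the last assertion.
\end{proof}

\subsection{Cones}\label{s3.3}

Let $(X,x)$ be a cone and put $r=d_x$. Let $U$ be a dilation invariant open set of regular points, and let $\xi$ be the real holomorphic vector field on $U$ which generates the dilations.

\begin{prop}\label{cone}
Let $S\subset U$ be a dilation invariant complex submanifold such that $S\cap\{r=1\}$ is compact.
\begin{enumerate}
\item The flow of $J\xi$ on $S$ lies in a compact torus of biholomorphisms which preserve $r$ and commute with dilations.
\item If $x\notin S$ and $\dim S\geq2$, then each component of $S$ is biholomorphic to $\Co^\circ$ for an affine cone $\Co$. The function $r$ is proper from $\Co^\circ$ to $(0,\infty)$ and tends to zero at the vertex.
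\end{enumerate}
\end{prop}
\begin{proof}
We have $|\xi|_g\leq r$ and $|dr|_g\leq1$ almost everywhere, and $\xi(r)=r$. So $r\,dr=g(\xi,\cdot)$, and $J\xi$ preserves $r$. Hence $\xi$ generates an action $\phi_\zeta$ of $\C$ on $S$. For $y\neq y'$, the subharmonic function $\log d(\phi_\zeta y,\phi_\zeta y')-\operatorname{Re}\zeta$ is bounded above, so it is constant. Thus $J\xi$ acts by isometries of the proper space $S\cup\{x\}$ fixing $x$. The closure of this flow is the required torus.

For (2) we may assume that $S$ is connected. Choose $\xi'$ near $\xi$ so that $J\xi'$ generates a circle in the torus. The field $\xi'$ commutes with dilations, so it is complete, and its time one flow multiplies $r$ by at least $2$. We obtain a proper holomorphic action of $\C^*$ with finite stabilizers and compact quotient, which we make effective. So $S$ is the complement of the zero section in an orbifold line bundle $L^{-1}$ over a compact complex orbifold, and $r\to0$ at the zero section.

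Adding to $r^2$ a small multiple of a function from Lemma \ref{spsh}, we obtain a strongly pseudoconvex neighborhood of the zero section. On an irreducible compact analytic subset of positive dimension the psh function $r^2$ is constant, and the constant is zero by Lemma \ref{spsh}. So the zero section is exceptional. By Grauert's criterion \cite{Gr}, $L$ is ample, and contracting the zero section gives an affine cone.
\end{proof}

\subsection{Vanishing of symplectic homology}\label{s3.4}

Let $N=\C^k\times N'$ be as in Proposition \ref{euclid}, with $k<n$. Let $r'$ be the distance on $N'$ from a point $x$. We do not know that $N'$ itself is a limit of smooth K\"ahler--Hadamard manifolds, so we study it through the product $(\C^*)^k\times N'$.

\begin{prop}\label{vanish}
Let $\rho\geq0$ be a smooth strictly psh function on $\{r'<4\}\subset N'$. Suppose that $1$ is a regular value and that $W=\{\rho\leq1\}$ is a compact subset of $\{r'<2\}$. Then $SH(W)=0$.
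\end{prop}
\begin{proof}
The function $A(z)=\sum_{\alpha=1}^k(\log|z_\alpha|)^2$ is strictly psh on $(\C^*)^k$, and the associated Liouville manifold is $T^*T^k$. The Stein domain $\Pi=\{A+\rho\leq1\}$ has the product Liouville form and contains the product of the two skeleta. By (S3) it suffices to prove that $SH(\Pi)=0$. Put
$$\varphi=A+r'^2,\qquad K=\{A\leq12,\ r'^2\leq12\}.$$
Then $\varphi<5$ on $\Pi$ and $\varphi\geq12$ on $\partial K$. We identify $K$ with a subset of $M_i$ by the maps $\chi_i$ of Section \ref{s2.3}.

\begin{clm}\label{subcrit}
For large $i$ there are smooth functions $\varphi_i$ on $K$, converging uniformly to $\varphi$, which are strictly psh for $J_i$, are Morse, and have only critical points of index at most $k$.
\end{clm}

Assume this for now. We may suppose that $8$ is a regular value of $\varphi_i$. Then $\Omega=\{\varphi_i\leq8\}$ is a Stein domain in the interior of $K$, and $SH(\Omega)=0$ by (S1). For large $i$ the function $A+\rho$ is strictly psh for $J_i$. For a large constant $\Lambda'$, the function
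$$\psi=\rmax\big(A+\rho,\ \Lambda'(\varphi_i-7)\big)$$
equals its second argument near $\partial\Omega$ and its first argument near $\Pi$. It makes $\Omega$ a Stein domain in which $\Pi=\{\psi\leq1\}$. By (S2), $SH(\Pi)$ vanishes for the complex structure $J_i$, and hence for $J$.
\end{proof}

\begin{proof}[Proof of Claim \ref{subcrit}]
Let $x_i\to(0,x)$, let $b$ and $e$ be as in Lemma \ref{split}, and put $G(z)=A(z)-|z|^2$. Let $\Lambda$ bound $|\nabla G|$ on $\{A\leq13\}$. Define
$$\varphi_i=d_{x_i}^2+G\circ b+\Lambda e .$$
This converges uniformly to $\varphi$. Since $0\leq\nabla^2b_\alpha\leq\nabla^2(b_\alpha+b'_\alpha)$, the term $\Lambda\nabla^2e$ absorbs the second derivatives of $b$. So at every point
$$\nabla^2\varphi_i\geq2(g_i-b^*g_0)+b^*\nabla^2A .$$
By \eqref{strain} and Proposition \ref{euclid}, in a suitable unitary frame the right side is uniformly within $o(1)$ of the form $\nabla^2A\oplus2g_0$ on $\C^k\oplus\C^{n-k}$. The Hermitian part of this form is positive definite, so $\varphi_i$ is strictly psh. Each of the $k$ blocks of $\nabla^2A$ has positive trace. So $\nabla^2\varphi_i$ is positive definite on a subspace of real codimension at most $k$. Both properties persist under a small perturbation which makes $\varphi_i$ Morse.
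\end{proof}

\section{A smoothness criterion for affine cones}\label{s4}

This section does not involve the metrics. Its main result is

\begin{thm}\label{smooth}
Let $\Co$ be an affine cone of dimension $m\geq2$. If its link is the contact boundary of a contractible Stein domain $W$ with $SH(W)=0$, then $\Co\simeq\C^m$.
\end{thm}

A positively graded ring which is regular at the vertex is a polynomial ring. So we assume in Sections \ref{s4.1} and \ref{s4.2} that $o$ is singular, and derive a contradiction.

\subsection{The minimal log discrepancy}\label{s4.1}

The link is a homology sphere. By the Gysin sequence $H^1(\Y;\Q)=0$, and $H^2(\Y;\Q)$ is spanned by $c_1(L)$. Hence
\begin{equation}\label{pic}
\operatorname{Pic}(\Y)\otimes\Q=\Q\cdot L .
\end{equation}
Write $-K_\Y\sim_\Q aL$. The Reeb flow on the link is the circle action. It is unitary for the metric $\ii\partial\bar\partial\rho_0$, and it acts with weight $a$ on a $\Q$-trivialization of the canonical bundle. So a closed orbit of angle $2\pi\tau$ has mean index $2a\tau$.

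Suppose that $a\leq0$. Perturb the contact form so that the closed orbits below a given period are nondegenerate. Their Conley--Zehnder indices are then bounded above in terms of $m$ only. The group $SH^{+,S^1}(W)$ is a direct limit of homologies of complexes generated by such orbits \cite{BO}. So it vanishes in large degrees, contrary to (S4). Thus $\Co$ is a Fano cone, and Theorem \ref{LZa} and (S4) give
\begin{equation}\label{mld}
\mld(\Co)=m .
\end{equation}

A singular point of a surface has minimal log discrepancy at most one, so $m\geq3$. The handles of $W$ have index at most $m\leq2m-3$. Therefore $\pi_1(\Co^\circ)=\pi_1(\partial W)=\pi_1(W)=1$.

\subsection{Polynomial curves of minimal order}\label{s4.2}

We construct a vector field on $\Co$ which moves the vertex. Vector fields of negative degree are used in a similar way by Wahl \cite{Wa}. Ours comes from a minimal family of curves, as in Mori's work \cite{Mo} and its orbifold version \cite{LZ2}.

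Choose homogeneous generators $h_\nu$ of $R$, of degrees $d_\nu$, and let $D$ be a common multiple of the $d_\nu$. The \emph{order} of a nonconstant morphism $f:\mathbb A^1\to\Co$ is
$$\tau(f)=\max_\nu\frac{\deg(h_\nu\circ f)}{d_\nu}\in\tfrac1D\mathbb Z_{>0}.$$
Its \emph{leading term} is the point $y\in\Co^\circ$ such that $h_\nu(y)$ is the coefficient of $s^{\tau(f) d_\nu}$ in $h_\nu(f(s))$. This coefficient is understood to be zero if the exponent is not an integer.

Every $\C^*$-torsor on $\mathbb A^1$ is trivial. So by Proposition \ref{LZb} (1) there are nonconstant morphisms $\mathbb A^1\to\Co^\circ$. Choose one, $f_0$, of minimal order $\tau=q/\ell$, with $q,\ell$ coprime, and let $y$ be its leading term. The morphisms $\mathbb A^1\to\Co$ of order $\tau$ and leading term $y$ form an affine algebraic set. Let $Q$ be a component of maximal dimension through $f_0$. The curves avoiding $o$ form a Zariski open subset of $Q$. The variety $Q$ is invariant under translations of $s$, and under the $\C^*$ action
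$$(\lambda f)(s)=\lambda^q\cdot f(\lambda^{-\ell}s).$$
This action has positive weights on the lower coefficients of the $h_\nu\circ f$. So it contracts $Q$ to the curve $\gamma\in Q$ given by $h_\nu(\gamma(s))=h_\nu(y)s^{\tau d_\nu}$. Notice that $\gamma(0)=o$ and $\gamma(1)=y$.

\begin{lem}\label{finite}
The evaluation map $\mathrm{ev}:Q\to\Co$, $f\mapsto f(0)$, is finite.
\end{lem}
\begin{proof}
The map is homogeneous, so it suffices to show that $\mathrm{ev}^{-1}(o)=\{\gamma\}$. Suppose $f(0)=o$ and $f\neq\gamma$. Then
$$\alpha:=\min_\nu\ord_0(h_\nu\circ f)/d_\nu<\tau .$$
We use a rescaling in the manner of Brody. Put $|\cdot|=\max_\nu|h_\nu|^{1/d_\nu}$ on $\Co$, and take $f_j\to f$ in $Q$ avoiding $o$. Fix a closed disc about $0$ which contains no other point of $f^{-1}(o)$. Let $\epsilon_j>0$ be the minimum of $|f_j|$ on it, attained at $s_j$. Let $t_j$ be the least radius such that the maximum of $|f_j|$ on $\{|s-s_j|\leq t_j\}$ is $2\epsilon_j$. Then $\epsilon_j,s_j,t_j\to0$.

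The curves $\epsilon_j^{-1}\cdot f_j(s_j+t_js)$ have bounded degree and are bounded on the unit disc. So they subconverge to a morphism $\tilde f$ with $|\tilde f|\geq1=|\tilde f(0)|$, and the maximum of $|\tilde f|$ on the unit disc is $2$. Thus $\tilde f$ is nonconstant and avoids $o$. Let $h$ be a general linear combination of the $h_\nu^{D/d_\nu}$. Then $h\circ f$ vanishes to order $D\alpha$ at $0$, and $h\circ\tilde f$ has $D\tau(\tilde f)$ zeros. By Hurwitz's theorem $\tau(\tilde f)\leq\alpha<\tau$, which contradicts the choice of $\tau$.
\end{proof}

Let $T$ be the tangent bundle of $\Co^\circ$, viewed also as a bundle on $\Y$. A section of $T^{\otimes p}$ over $\Co^\circ$ is \emph{homogeneous of degree} $d$ if it is a section of $T^{\otimes p}\otimes L^d$ over $\Y$.

\begin{lem}\label{slope}
The map $\mathrm{ev}$ is surjective, and a nonzero homogeneous section of $T^{\otimes p}$ has degree at least $-p/\tau$.
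\end{lem}
\begin{proof}
A curve $f\in Q$ avoiding $o$ gives a map $F(u,v)=u^q\cdot f(v/u^\ell)$ from $\C^2\setminus\{0\}$ to $\Co^\circ$, with $F(0,1)=y$. It is equivariant, so it defines a representable morphism $\bar f:\mathbb P(1,\ell)\to\Y$ with $\bar f^*L=\O(q)$. Conversely, a deformation of $\bar f$ with fixed value at $\infty$ comes from such a map $F$, unique up to finitely many choices. The Euler sequence $0\to\O\to T\to T_\Y\to0$ and $\chi(\O(-1))=0$ give $\chi(\bar f^*T(-1))=\chi(\bar f^*T_\Y(-1))$. So for $f=f_0$, and for general $f\in Q$,
$$m=\mld(\Co)\leq\chi(\bar f^*T(-1))\leq\dim Q\leq m,$$
by \eqref{mld}, Proposition \ref{LZb} (2) and Lemma \ref{finite}. In particular $\mathrm{ev}$ is surjective.

Take $f$ general, and write $\bar f^*T=\bigoplus_{i=1}^m\O(c_i)$ using \cite{MT}. Tangent vectors to $Q$ at $f$ are sections of $\bar f^*T(-1)$. By generic smoothness of $\mathrm{ev}$ they generate the fiber at $0$, so all $c_i\geq1$. Since
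$$m=\chi(\bar f^*T(-1))=\sum_i\lceil c_i/\ell\rceil,$$
all $c_i\leq\ell$. A nonzero section of $T^{\otimes p}\otimes L^d$ is nonzero along a general $\bar f$. Hence $p\ell+qd\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The velocity $v(f)=f'(0)$ is a section of $\mathrm{ev}^*T$ over $Q\setminus\{\gamma\}$. It is nonzero because $Q$ is translation invariant. If we normalize degrees on $Q$ so that $\mathrm{ev}^*$ preserves them, then $v$ is homogeneous of degree $-1/\tau$.

\begin{clm}\label{descend}
The section $v$ is the pull-back of a vector field $\partial$ on $\Co^\circ$.
\end{clm}

By normality $\partial$ is then a derivation of $R$. Translation invariance gives $(h\circ f)'=(\partial h)\circ f$ for all $h\in R$ and all $f\in Q$ avoiding $o$. By continuity this also holds for $f=\gamma$. A derivation preserves the maximal ideal $\mathfrak m$ of an isolated singular point \cite{Sei}. So for $h\in\mathfrak m$ all derivatives of $h\circ\gamma$ vanish at $0$. This contradicts $\gamma(1)=y\neq o$.
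\end{proof}

\begin{proof}[Proof of Claim \ref{descend}]
Let $\pi:\widetilde Q\to\Co$ be the Galois closure of $\mathrm{ev}$, with group $\Gamma$. It is the normalization of a component of a fiber power of $Q$ over $\Co$. So it carries a $\C^*$ action commuting with $\Gamma$, and its regular functions of degree zero are constant. The conjugates of $v$ are sections of $\pi^*T$ of degree $-1/\tau$. Choose a maximal generically independent set $v_1,\dots,v_p$ among them, and put $w=v_1\wedge\dots\wedge v_p$.

We first show that $w$ does not vanish along a divisor. The conjugates of $w$ are proportional at the generic point, so their tensor product is $\Gamma$-invariant. It descends to a nonzero section $\sigma$ of $(\Lambda^pT)^{\otimes|\Gamma|}\subset T^{\otimes p|\Gamma|}$, of degree $-p|\Gamma|/\tau$. If $w$ vanishes along a divisor, then $\sigma$ vanishes along a $\C^*$-invariant divisor. By \eqref{pic}, a multiple of this divisor is defined by a homogeneous function $h$ of positive degree. For large $j$ the section $\sigma^{\otimes j}/h$ is regular, and it violates Lemma \ref{slope}.

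By Cramer's rule, every conjugate of $v$ is now a combination of the $v_i$ with coefficients of degree zero which are regular in codimension one. These coefficients are constant. So $\Gamma$ acts on the complex vector space $H$ spanned by the $v_i$, and no nonzero element of $H$ vanishes along a divisor. Hence an element of $\Gamma$ which fixes a divisor pointwise acts trivially on $H$. Let $\Gamma_0$ be the subgroup generated by such elements. By purity of the branch locus, $\widetilde Q/\Gamma_0\to\Co$ is \'etale over $\Co^\circ$. Since $\Co^\circ$ is simply connected, $\Gamma_0=\Gamma$. Thus $v$ is $\Gamma$-invariant.
\end{proof}

\subsection{Fillings of the sphere}

To apply Theorem \ref{smooth} we need to transfer coordinates from the cone to nearby fillings. Stability results of this kind are classical in CR geometry. We include a short proof of the version that we use.

\begin{lem}\label{fill}
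Let $N'_j$ be complex manifolds of dimension $m\geq2$, having a smooth strictly psh function near each compact set. Let $\chi_j$ be open embeddings of the shells $\{\epsilon_j<|w|<4\}\subset\C^m$ into $N'_j$, where $\epsilon_j\to0$, such that $\chi_j^*J$ converges to the standard complex structure in $C^\infty_{loc}$. Suppose that $\chi_j\{|w|=s\}$ bounds a compact domain $D_j(s)$, and that $D_j(s')\setminus D_j(s)=\chi_j\{s<|w|\leq s'\}$ for $s<s'$. Then for large $j$ there are holomorphic embeddings $F_j:D_j(1)\to\C^m$ with $F_j\circ\chi_j\to w$ locally uniformly.
\end{lem}
\begin{proof}
We suppress $\chi_j$. Fix a small $\epsilon>0$. For large $j$ the function $\varphi=\log(|w|^2+\epsilon^2)$ is strictly psh on $\{\epsilon/4\leq|w|\leq3\}\subset N_j'$. We make it a strictly psh function on $D_j(3)$, unchanged where $|w|\geq\epsilon$, by replacing it with $\rmax(\varphi,c+\psi_j)$. Here $c$ is the value of $\varphi$ at $|w|=\epsilon/2$, and $\psi_j$ is a very small strictly psh function. In particular the interior of $D_j(3)$ is Stein.

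Let $\eta(|w|/\epsilon)$ be a cutoff which vanishes for $|w|\leq\epsilon$ and equals one for $|w|\geq2\epsilon$. For $h\in\{1,w_1,\dots,w_m\}$ let $\sigma$ be the $(m,0)$ part, on $N_j'$, of $\eta h\,dw_1\wedge\dots\wedge dw_m$. On the support of $d\eta$ the Levi form of $\varphi$ is at least $c'\epsilon^{-2}$ and $e^{-\varphi}\leq\epsilon^{-2}$. So for the metric $\ii\partial\bar\partial\varphi$ we have
$$\limsup_{j\to\infty}\int_{D_j(3)}|\bar\partial\sigma|^2e^{-\varphi}\leq C\epsilon^{2m-2}.$$
Since $\varphi\leq C$, H\"ormander's estimate for $(m,1)$-forms corrects $\sigma$ to a holomorphic form, with the same bound on the squared $L^2$ norm of the correction. Now let $\epsilon\to0$ slowly. We obtain holomorphic $m$-forms $\sigma_j^0,\dots,\sigma_j^m$ which converge smoothly to the forms $h\,dw_1\wedge\dots\wedge dw_m$ on compact subsets of $\{0<|w|<3\}$.

The form $\sigma_j^0$ has no zeros near $\partial D_j(2)$. A Stein manifold of dimension at least two contains no compact hypersurface, so $\sigma_j^0$ has no zeros in $D_j(2)$. Put $F_j=(\sigma_j^1/\sigma_j^0,\dots,\sigma_j^m/\sigma_j^0)$. For the same reason its Jacobian has no zeros in $D_j(2)$. On $\partial D_j(2)$ it is $C^1$ close to the inclusion of the sphere. Counting preimages by the winding number, we see that it is injective in the interior.
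\end{proof}

\section{Proof of the main theorems}\label{s5}

We prove Theorem \ref{charts} in Section \ref{s5.1}, and deduce Theorem \ref{main} in Section \ref{s5.2}.

\subsection{Uniform charts}\label{s5.1}

By scaling and precompactness, Theorem \ref{charts} is the case $l=0$ of

\begin{prop}\label{induction}
If $(M_i,x_i)\to(Z,x)$ with $M_i\in\M$, and $Z$ splits $\R^l$, then $x$ is regular.
\end{prop}

We use downward induction on $l$, combined with a choice of scale like the one in Anderson's estimate of the harmonic radius \cite{An}. By Lemma \ref{split} the statement is vacuous for $l>2n$. Assume it for $l+1$. By Remark \ref{diag} it then holds for $l+1$ also for sequences in $\Reg$. Suppose that $Z$ splits $\R^l$ and that $\kappa(x_i,1)\to0$. We reach a contradiction in four steps.

\medskip
\noindent\textbf{Reduction to split complex manifolds.} Fix a small $\epsilon>0$, and let $R_i$ be as in Lemma \ref{split}. For large $i$ the pair $(y,s)=(x_i,1)$ satisfies $\kappa(y,s)\leq\epsilon$. Whenever there is a pair $(y',s')$ with
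$$s'\leq s/2,\qquad d(y,y')\leq R_is/4,\qquad\kappa(y',s')\leq\epsilon,$$
we replace $(y,s)$ by $(y',s')$. The points stay in $B(x_i,R_i/2)$. The process stops, because on a compact subset of a smooth K\"ahler manifold $\kappa\geq1/(2\sqrt n)$ at all small scales.

Recenter $M_i$ at the final point, and rescale so that the final scale is one. A subsequence converges to a space $N$, which splits $\R^l$ by Lemma \ref{split}. Now $\kappa(\cdot,1/2)>\epsilon$ on larger and larger balls, so $N\in\Reg$. By \eqref{lift}, $\kappa(\cdot,1)\leq\epsilon$ at the base point of $N$. Letting $\epsilon\to0$, we obtain $(N_j,x_j)\in\Reg$ which split $\R^l$ and satisfy
\begin{equation}\label{bad}
\kappa(x_j,1)\to0 .
\end{equation}

\medskip
\noindent\textbf{Reduction to a cone.} We may assume that $(N_j,x_j)$ converges. Since $\kappa(x_j,s)\leq\kappa(x_j,1)/s$ for $s\leq1$, \eqref{bad} is preserved if we blow up by factors tending to infinity slowly enough. So we may assume that the limit is a cone $(X,x)$. By the induction hypothesis $X$ does not split $\R^{l+1}$, and therefore neither does $N_j$ for large $j$. Proposition \ref{euclid} now gives $l=2k$ and holomorphic splittings
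$$N_j=\C^k\times N_j',\qquad m:=\dim_\C N'_j=n-k.$$

If $m=0$, then $N_j=\C^n$, which contradicts \eqref{bad}. If $m=1$, the ball of radius $1/2$ about $x_j$ in $N_j'$ is a contractible, relatively compact domain in a contractible Riemann surface. So it is a disc. A slightly smaller closed disc contains the ball of radius $1/4$, and its product with a fixed polydisc in $\C^k$ contradicts \eqref{bad}. Thus $m\geq2$.

Passing to a subsequence, $X=\C^k\times X'$, where $X'=\lim N_j'$ is a metric cone with vertex $x$. Every point $y$ of $U=\C^k\times(X'\setminus\{x\})$ is regular. Otherwise $\kappa(y_j,1)\to0$ along a subsequence. A slow blow-up at $y_j$ preserves this and converges to the tangent cone at $y$. That cone splits $\R^{l+1}$, contrary to the induction hypothesis.

So we may assume that $N_j\to X$ smoothly on $U$. The translations of $U$ and its projection to $\C^k$ are holomorphic, being limits of those of $N_j$. Hence $S=X'\setminus\{x\}$ is a complex submanifold of $U$. Composing the maps $\chi_j$ with the projections $N_j\to N_j'$, we see that $N_j'\to X'$ smoothly on $S$.

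\medskip
\noindent\textbf{Smoothness of the cone.} By Remark \ref{diag} and Proposition \ref{cone}, $S$ is a finite disjoint union of punctured affine cones. Let $\rho_0$ be a homogeneous strictly psh function on each of them, scaled so that $\{\rho_0\leq1\}\subset\{r<1\}$. Choose $c$ with $\{r\leq5\}\subset\{\rho_0<c\}$.

For large $j$ we transplant $\rho_0$ to a large shell in $N_j'$, where it is strictly psh and has no critical points. For $1/4\leq s\leq c$ the level set $\{\rho_0=s\}$ bounds a compact domain $W_j(s)$, namely the union of a small metric ball about $x_j$ and the part of the shell where $\rho_0\leq s$. We have
$$W_j(1)\subset\{r'<2\}\subset\{r'<4\}\subset W_j(c).$$
The inclusion $W_j(1)\subset W_j(c)$ is a homotopy equivalence, and it factors through a ball in a CAT(0) space. So $W_j(1)$ is contractible.

By Lemma \ref{spsh} there is a very small smooth strictly psh function $\psi_j$ near $W_j(c)$. Put $\rho=\rmax(\rho_0,\frac12+\psi_j)$, extended by $\frac12+\psi_j$ over $W_j(1/4)$. This makes $W_j(1)$ a Stein domain, and $SH(W_j(1))=0$ by Proposition \ref{vanish}. Since $m\geq2$ its boundary is connected, so $S$ is connected. By Gray's stability theorem this boundary is contactomorphic to the link of $S$. Theorem \ref{smooth} now gives a biholomorphism $w:S\to\C^m\setminus\{0\}$, with $w\to0$ at $x$.

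\medskip
\noindent\textbf{Conclusion.} Apply Lemma \ref{fill} to $N_j'$, with the domains $D_j(s)$ defined in the same way as $W_j(s)$. For fixed $s<1$, the image $F_j(D_j(s))$ lies between the balls of radii $s\pm o(1)$ about $0$. Also $D_j(s)$ contains a metric ball about $x_j$ whose radius is independent of $j$, and it lies in the ball of radius $1/2$ if $s$ is small. In particular $F_j(x_j)\to0$. So $F_j^{-1}$ maps a fixed small closed polydisc centered at $F_j(x_j)$ into the ball of radius $1/2$, and the image contains a ball of fixed radius. Taking the product with a fixed polydisc in $\C^k$ contradicts \eqref{bad}. This proves Proposition \ref{induction} and Theorem \ref{charts}. \qed

\subsection{Global coordinates}\label{s5.2}

Now let $M$ be as in Theorem \ref{main}, so that $M\in\M$ for some $V$. Fix $x\in M$. As in \cite{DS,Liu}, we compare holomorphic functions of given growth on $M$ with homogeneous functions on the asymptotic cone.

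Put $\pi_s(v)=\exp_x(sv)$. On $T_xM$ the distances $s^{-1}d(\pi_sv,\pi_sv')$ increase with $s$. The limiting distance is complete, and it is proper by volume doubling. The resulting space $X$ is the asymptotic cone of $M$, and its dilations are $\delta_t(v)=tv$. By Dini's theorem the maps $\pi_s:X\to(M,s^{-2}g)$ are Gromov--Hausdorff approximations as $s\to\infty$.

By Theorem \ref{charts}, every sequence $s_i\to\infty$ has a subsequence which induces a complex structure on $X$. This structure does not depend on the sequence. Indeed, given two sequences we may assume $s_i\leq s_i'$. The maps
$$\pi_{s_i}\circ\pi_{s_i'}^{-1}:(M,s_i'^{-2}g)\to(M,s_i^{-2}g)$$
converge to the identity of $X$. They satisfy the hypotheses of Lemma \ref{holo}, by \eqref{pinch} and the convergence of the volume ratio.

Apply Proposition \ref{cone} (1) with $S=X$. The torus action can be diagonalized in holomorphic coordinates $w_\alpha$ near the vertex. In these coordinates
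$$w_\alpha\circ\delta_t=t^{a_\alpha}w_\alpha,\qquad a_\alpha>0 .$$
Extending the $w_\alpha$ by homogeneity identifies $X$ with $\C^n$. We give $w_\alpha$ the degree $a_\alpha$.

By Section \ref{s2.3}, for large $j$ there are holomorphic embeddings $\Psi_j:2P\to M$ with $\Psi_j(0)=x$ and $\sup2^{-j}d(\Psi_j,\pi_{2^j})\to0$. They exist along the whole sequence, because each subsequence has a further subsequence along which they exist. Since $\pi_{2^j}=\pi_{2^{j+1}}\circ\delta_{1/2}$,
\begin{equation}\label{trans}
\Psi_{j+1}^{-1}\circ\Psi_j\to\delta_{1/2}\quad\text{uniformly on }P .
\end{equation}
For fixed $0<\epsilon\leq1$, the set $\Psi_j(\epsilon P)$ lies between two balls about $x$ with radii comparable to $2^j$.

Let $\O_\lambda$ be the space of holomorphic functions on $M$ which are $O(1+d_x^\lambda)$. Let $H_\lambda$ be the span of the monomials in $w$ of degree less than $\lambda$.

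\begin{lem}\label{dimension}
Suppose $\lambda>0$ is not the degree of a monomial. Then $\dim\O_\lambda=\dim H_\lambda$. For each $p\in H_\lambda$ there are $f^{(j)}\in\O_\lambda$ with $f^{(j)}\circ\Psi_j\to p$ locally uniformly on $P$.
\end{lem}
\begin{proof}
Let $H$ be the Hardy space of $P$, in which the monomials are orthonormal. Let $T_j$ be $2^\lambda$ times composition with $\Psi_{j+1}^{-1}\circ\Psi_j$. As $\delta_{1/2}(P)$ is relatively compact in $P$, \eqref{trans} shows that $T_j$ converges in operator norm to a diagonal operator. On $H=H_\lambda\oplus H_\lambda^\perp$ the limit has the form $A\oplus B$, with $\|A^{-1}\|<1$ and $\|B\|<1$.

For large $j_0$, the rule $f_j=2^{-\lambda (j-j_0)}f\circ\Psi_j$ identifies $\O_\lambda$ with the space of bounded sequences $(f_j)_{j\geq j_0}$ in $H$ such that $f_j=T_jf_{j+1}$. Write $f_j=(p_j,q_j)$. The equation becomes
$$p_{j+1}=A^{-1}p_j+E_j'f_{j+1},\qquad q_j=Bq_{j+1}+E_j''f_{j+1},$$
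where $\|E_j'\|+\|E_j''\|\to0$. If $p_{j_0}$ is prescribed, the right sides define a contraction of the space of bounded sequences. So each $p_{j_0}\in H_\lambda$ determines exactly one bounded solution. It satisfies $\|q_{j_0}\|=o(1)\|p_{j_0}\|$ as $j_0\to\infty$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\O_{\leq a}=\bigcap_{\lambda>a}\O_\lambda$. Then $\O_{\leq a}\cdot\O_{\leq a'}\subset\O_{\leq a+a'}$. By Lemma \ref{dimension}, $\O_{\leq a}=\O_\lambda$ for $\lambda$ slightly larger than $a$, and its dimension is the number of monomials of degree at most $a$. The lemma also gives maps $G_j:M\to\C^n$, with $\alpha$-th component in $\O_{\leq a_\alpha}$, such that $G_j(x)=0$ and $G_j\circ\Psi_j$ converges to the identity locally uniformly on $P$.

For large $j$ the map $G_j$ is injective on $\Psi_j(\frac12P)$, and its image contains $\frac14P$. In particular its components are algebraically independent. So the monomials of degree at most $a$ in these components are linearly independent elements of $\O_{\leq a}$. By the dimension count they form a basis. Thus the components of $G_j$ freely generate the ring of holomorphic functions of polynomial growth.

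Fix a large $j_0$ and put $u=G_{j_0}$. For $j\geq j_0$ we have $G_j=\widehat G_j\circ u$, where $\widehat G_j$ is a polynomial automorphism of $\C^n$. Any two points of $M$ lie in $\Psi_j(\frac12P)$ for large $j$, so $u$ is injective.

For each $\epsilon>0$, any compact subset of $M$ lies in $\Psi_j(\epsilon P)$ for large $j$. Hence $G_j\to0$ locally uniformly on $M$. The components of $G_j$ lie in a fixed finite dimensional space, so the coefficients of $\widehat G_j$ tend to zero. Given $p\in\C^n$, we therefore have $\widehat G_j(p)\in\frac14P\subset G_j(M)$ for large $j$. So $p\in u(M)$. Thus $u$ is a holomorphic bijection, which proves (I) and (II).
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{BO} F. Bourgeois and A. Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).

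\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CT} A. Chau and L.-F. Tam, \emph{On the complex structure of K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 73 (2006).

\bibitem{Ci} K. Cieliebak, \emph{Handle attaching in symplectic homology and the chord conjecture}, J. Eur. Math. Soc. 4 (2002).

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.

\bibitem{DL} J. Dai and G. Liu, \emph{Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds}, arXiv:2612.26793.

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).

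\bibitem{Gr} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).

\bibitem{GW1} R. Greene and H. Wu, \emph{Function theory on manifolds which possess a pole}, Lecture Notes in Math. 699, Springer, 1979.

\bibitem{GW2} R. Greene and H. Wu, \emph{Gap theorems for noncompact Riemannian manifolds}, Duke Math. J. 49 (1982).

\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem{La} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{Chern--Ricci flows on noncompact complex manifolds}, J. Differential Geom. 115 (2020).

\bibitem{LZ1} C. Li and Z. Zhou, \emph{K\"ahler compactification of $\C^n$ and Reeb dynamics}, arXiv:2409.10275.

\bibitem{LZ2} C. Li and Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv:2502.11847.

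\bibitem{Liu} G. Liu, \emph{On Yau's uniformization conjecture}, Camb. J. Math. 7 (2019).

\bibitem{LN} A. Lytchak and K. Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019).

\bibitem{MT} J. Martens and M. Thaddeus, \emph{Variations on a theme of Grothendieck}, Compos. Math. 152 (2016).

\bibitem{McD} D. McDuff, \emph{The symplectic structure of K\"ahler manifolds of nonpositive curvature}, J. Differential Geom. 28 (1988).

\bibitem{McL} M. McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. 204 (2016).

\bibitem{MSY} N. Mok, Y.-T. Siu and S.-T. Yau, \emph{The Poincar\'e--Lelong equation on complete K\"ahler manifolds}, Compositio Math. 44 (1981).

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

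\bibitem{Na} K. Nagano, \emph{Asymptotic topological regularity of CAT(0) spaces}, arXiv:2104.01330.

\bibitem{Oa} A. Oancea, \emph{The K\"unneth formula in Floer homology for manifolds with restricted contact type boundary}, Math. Ann. 334 (2006).

\bibitem{Ri} A. Ritter, \emph{Topological quantum field theory structure on symplectic cohomology}, J. Topol. 6 (2013).

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.

\bibitem{Sei} A. Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967).

\bibitem{Se} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996).

\bibitem{SY} Y.-T. Siu and S.-T. Yau, \emph{Complete K\"ahler manifolds with nonpositive curvature of faster than quadratic decay}, Ann. of Math. 105 (1977).

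\bibitem{Vi} C. Viterbo, \emph{Functors and computations in Floer homology with applications, I}, Geom. Funct. Anal. 9 (1999).

\bibitem{Wa} J. Wahl, \emph{A cohomological characterization of $\mathbb P^n$}, Invent. Math. 72 (1983).

\bibitem{Wu} H. Wu, \emph{Negatively curved K\"ahler manifolds}, Notices Amer. Math. Soc. 14 (1967).

\end{thebibliography}

\end{document}
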